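# The rank problem is decidable for all finitely generated Kleinian groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The *rank* of a group is the least size of a generating set. It is not computable for word-hyperbolic groups in general [BMS].

**Previous results.** Kapovich and Weidmann [KW2] proved that the rank is computable for Kleinian groups that are torsion-free and word-hyperbolic. They had earlier treated locally quasiconvex hyperbolic groups under a restriction on torsion [KW1]. In [KW2] they list five open cases: lattices in $\mathbb H^3$, virtually free groups, virtually abelian groups, virtually nilpotent groups and 3-manifold groups. Their theorem is sometimes quoted for hyperbolic knot groups [Mo], but these contain $\mathbb Z^2$ and are not covered.

The groups in [KW2] have finitely many Nielsen classes of generating tuples of each size. This fails in the presence of cusps [HW]. The closest later result I know is due to Weidmann and Weller [WW]: a finitely generated torsion-free Kleinian group has finitely many isomorphism types of $k$-generated subgroups of infinite index. I know of no earlier rank algorithm for cusped hyperbolic 3-manifolds or for hyperbolic 3-orbifolds.

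**New results.** We remove both hypotheses of [KW2].

**Theorem A.** *There is an algorithm which, given a finite presentation of a group isomorphic to a discrete subgroup of $\mathrm{Isom}(\mathbb H^3)$, computes its rank and a generating set of that size.*

Torsion, cusps and orientation-reversing elements are all allowed. We deduce this from a more general statement.

Call a finitely generated subgroup $H\le G$ *fibred* if there are a finitely generated $W\le H$ and an element $t\in G$ normalising $W$ such that $\langle W,t\rangle$ has finite index in $G$. In particular $G$ itself is fibred. Let $\mathcal C$ be the class of finitely presented groups $G$ such that:

- $G$ is hyperbolic relative to a finite family of finitely generated virtually abelian subgroups (the family may be empty or $\{G\}$);
- every finitely generated subgroup of $G$ is undistorted or fibred.

**Theorem B.** *There is an algorithm whose input is a finite presentation of $G\in\mathcal C$, a solution of the membership problem for finitely generated subgroups of $G$, an integer $k\ge0$, and finite tuples $\mathbf l_1,\dots,\mathbf l_m$ in $G$. It decides whether there are $x_i,g_j\in G$ with*
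$$G=\langle x_1,\dots,x_k,\ g_1\mathbf l_1g_1^{-1},\dots,g_m\mathbf l_mg_m^{-1}\rangle.\tag{$*$}$$

**Corollary C.** *The rank is computable from a finite presentation for locally quasiconvex hyperbolic groups with arbitrary torsion (in particular virtually free groups), for limit groups, and for virtually nilpotent groups. The meridional rank of a hyperbolic link is computable.*

This settles four of the five cases above. General 3-manifold groups are not treated, and no complexity bound is claimed.

One of our lemmas also gives the following. Friedl and Löh conjectured the opposite [FL, Conjecture 1.5]; special targets were treated in [FL, ESW].

**Corollary D.** *It is decidable whether a given finitely presented group maps onto a given finitely generated virtually abelian group.*

**Method.** We factor a hypothetical epimorphism onto $G$ through graphs of groups taken from computable finite lists. We allow the epimorphism to change along the way, so no finiteness of Nielsen classes is needed. Section 4 deals with parabolic subgroups, Section 5 with torsion, and Section 6 with fibred subgroups.

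The overall strategy and the role of virtual fibres come from [KW1, KW2]. The folds are those of Stallings, Bestvina–Feighn and Dunwoody, and our blocks are close to the carrier graphs of groups of [WW]. Section 5 draws on the minimal carrier graphs of White and Souto, Forester's elementary deformations, and Linnell's accessibility count.

**Conventions.** Write $\mathrm{ad}(g)(x)=gxg^{-1}$. *Bounded* always means bounded by a number computable from the input data. The bound never depends on an unknown homomorphism.

## 2. Virtually abelian groups

Virtually abelian groups are finitely generated and given by presentations. In such a group $P$ we can find a free abelian normal subgroup $T$ of finite index, decide membership in subgroups, and present subgroups. Subgroups satisfy the ascending chain condition. We use three further facts.

**(V1)** *The solution set of a finite system of equations with constants in $P$ is a computable finite union of cosets of subgroups of $T^r$.* Once the unknowns are fixed modulo $T$, the system is linear over $\mathbb Z$.

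**(V2)** *Let $J$ be virtually abelian and $J_0\lhd J$ of finite index. The homomorphisms $J\to P$ with a given restriction to $J_0$ lie in finitely many conjugacy classes, and representatives are computable.* Two of them that agree modulo $T$ differ by a cocycle of $J/J_0$ with values in $T^{J_0}$. Coboundaries correspond to conjugations, and $H^1(J/J_0,T^{J_0})$ is finite. In particular we can list the finite subgroups of $P$ up to conjugacy.

**(V3)** *For a finite group $F$, one can compute a finite list containing every $\mathbb ZF$-lattice of rank $r$ up to isomorphism.* This is the effective Jordan–Zassenhaus theorem; here is a proof by Ash's well-rounded retraction. Take an invariant inner product whose shortest nonzero lattice vectors have length 1. Their span is invariant. If it is proper, shrink its orthogonal complement until a new shortest vector appears, and repeat. At the end the lattice has a basis of vectors of length at most $r$, and covolume at least the volume of a ball of radius $1/2$. Cramer's rule bounds the matrices of $F$ in this basis.

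We also use a theorem of Grunewald and Segal [GS, Algorithm A]. For an explicitly given arithmetic group and an explicitly given rational action, it is decidable whether two rational points lie in the same orbit, and an element carrying one to the other can be found.

**Lemma 2.1.** *Let $P$ be virtually abelian and $E_1,\dots,E_r,J\le P$. Let $B$ be finitely presented, with homomorphisms $\varepsilon_i:E_i\to B$. One can compute finitely many triples $(Q,\pi,\iota)$, where $Q$ is virtually abelian, $\pi:B\to Q$ is onto and $\iota:J\to Q$ is a homomorphism, with the following property.*

*Let $\psi:B\to P$ be such that each $\psi\varepsilon_i$ is conjugate to the inclusion, and let $p\in P$ satisfy $p^{-1}Jp\le\psi(B)$. Then for some triple there is a factorisation $\psi=\psi'\pi_0$, with $\pi_0:B\to Q$ onto and $\psi'$ injective, such that:*

1. *$\pi_0$ and $\pi$ agree up to conjugacy on each $\varepsilon_i(E_i)$ and on each finite subgroup;*
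2. *$\psi'\iota$ is conjugate to $\mathrm{ad}(p^{-1})|_J$ by an element of $\psi(B)$.*

*Proof.* Let $B_0$ be the intersection of the kernels of all homomorphisms $B\to P/T$, and let $M$ be its torsion-free abelianisation. Every $\psi$ kills $\ker(B_0\to M)$. So we may assume that $M\lhd B$, with $F=B/M$ of finite order $f$, and that $\psi(M)\le T$.

Branch over the finitely many possibilities modulo $T$ for $\psi$, for $p$, and for the elements conjugating the $\psi\varepsilon_i$ to the inclusions. Then $T$ is a known $\mathbb ZF$-lattice and $\psi|_M$ is a module map. It is known on the submodule $M_0$ generated by the groups $\varepsilon_i(E_i)\cap M$.

*Allowed automorphisms.* Let $\Theta$ be the group of module automorphisms of $M$ that fix $M_0$ pointwise and are congruent to 1 modulo $f^2$. Corestriction gives a cocycle $\tau:B\to M$ with $\tau|_M=f\cdot\mathrm{id}$. For $\theta=1+f^2u\in\Theta$, the formula
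$$\tilde\theta(b)=(f\,u\tau(b))\cdot b$$
defines an automorphism of $B$ extending $\theta$ and inducing the identity on $F$.

If $E\le B$ and $E\cap M\le M_0$, then $u\tau|_E$ factors through a subgroup of $F$. Hence $fu\tau|_E$ is a coboundary, and $\tilde\theta|_E$ is a conjugation. This applies to all the subgroups in (1).

*A decomposition of $M$.* Suppose $X\le X'$ are $\mathbb ZF$-lattices and $b$ kills the torsion of $X'/X$. Averaging a projection onto the saturation of $X$ gives a submodule $L\le X'$ with $X\oplus L\supseteq bfX'$. We use this three times.

Let $V\le T$ be the submodule generated by $\psi(M_0)$ and $f\cdot p^{-1}(J\cap T)p$. It is known, and it lies in $\psi(M)$. Compute $V_1$ with $\psi(M_0)\oplus V_1$ of finite index in $V$. Averaging a linear lift gives a module map $s:V_1\to M$ with $\psi s=f\cdot\mathrm{id}$.

Put $Z=M\cap\ker\psi$. As $Z/(Z\cap M_0)$ embeds in $M/M_0$, there is $L_1$ with $(Z\cap M_0)\oplus L_1$ of bounded index in $Z$. The sum $M_0+sV_1+L_1$ is then direct and has bounded index in $X=M\cap\psi^{-1}(V)$. As $M/X$ embeds in $T/V$, there is a further summand $L_2$ giving an embedding
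$$j:\Lambda=M_0\oplus V_1\oplus L_1\oplus L_2\longrightarrow M$$
which is the identity on $M_0$ and whose image has bounded index $b$.

*Finitely many $j$ modulo $\Theta$.* By (V3) we may take $L_1,L_2$ from a finite list. The map $j$ extends to an isomorphism $M'\to M$, where $M'$ is one of the finitely many modules between $\Lambda$ and $b^{-1}\Lambda$.

Fix $M'$ and a residue class of matrices modulo $f^2$. Whether this class contains a module isomorphism $M'\to M$ fixing $M_0$ is an orbit problem for a congruence subgroup of $GL(M)$. The group acts on the matrices of $F$ by conjugation and on generators of $M_0$ linearly. By [GS] we can decide this and find an isomorphism $j_0$ if there is one. Any other in the class differs from $j_0$ by an element of $\Theta$. So after replacing $\psi$ by some $\psi\tilde\theta$, the map $j$ belongs to a computable finite list.

*Conclusion.* The map $j$ determines $Z$, which is the saturation of $\ker(\psi|_{M_0})\oplus jL_1$. The group $\ker\psi/Z$ is a finite normal subgroup of $B/Z$. This leaves finitely many choices for $Q=B/\ker\psi$. Let $\pi$ be the quotient map and $\psi'$ the induced embedding.

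We also know $\psi$ on $M_0\oplus jV_1$, whose image has finite index in $V$. So $\psi'^{-1}\mathrm{ad}(p^{-1}):J\to Q$ is known on a normal subgroup of finite index. By (V2) it is conjugate to one of finitely many maps $\iota$. For the original $\psi$, take $\pi_0=\pi\tilde\theta^{-1}$. ∎

*Proof of Corollary D.* Apply the lemma with $r=0$ and $J=P$. Then $B$ maps onto $P$ if and only if some listed $\iota$ is an isomorphism. This is decidable for a map between virtually abelian groups. ∎

## 3. Effective relative hyperbolicity

A *structured group* is a finitely presented group $A$, with a solution of its word problem and generators of virtually abelian subgroups $P_i$ relative to which it is hyperbolic. Its finite generating set $S$ contains generators of the $P_i$.

Let $K$ be the Cayley graph with a *cone vertex* added for each coset $aP_i$ and joined to each element of that coset. The other vertices are *group vertices*. All edges have length 1. Write $d$ for the metric of $K$, put $|a|=d(1,a)$, and write $d_S$ for the word metric.

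Dahmani and Guirardel [DG] give an algorithm whose input is a finite presentation, a solution of the word problem, and generators of finitely many subgroups. It halts exactly when the group is hyperbolic relative to these subgroups. It then outputs presentations of them and a linear relative isoperimetric constant.

From this constant we compute an integer $\delta\ge1$ such that triangles in $K$ are $\delta$-slim. Osin's bound on isolated components [Os, Lemma 2.27] gives:

**(K1)** For each $\theta$ we can compute a finite set $\Pi_i(\theta)\subset P_i$ containing every $p\in P_i$ that is joined to 1 by a path of length at most $\theta$ avoiding the cone vertex $P_i$.

Consequently we can decide membership in $P_i$, list the embedded circuits of a given length through a given edge, and compute distances in $K$.

We use angles, as in work of Dahmani. For a cone vertex $z$ and vertices $x,y\ne z$, let $\angle_z(x,y)$ be the supremum of the distances in $K\setminus z$ between the second vertices of geodesics $[z,x]$ and $[z,y]$. This satisfies the triangle inequality. Put $\kappa=10\delta$.

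**(K2)** If some geodesic $[x,y]$ avoids $z$, then $\angle_z(x,y)\le\kappa$.

To see this, follow $[z,x]$ and $[z,y]$ to distance $\delta+1$ from $z$, or to their ends. Then cross the slim triangle, using $[x,y]$ if necessary. This path avoids $z$ and has length at most $8\delta+2$. The argument works in any $\delta$-hyperbolic graph.

By (K1) and (K2), for group vertices $x,y$ a bound on $d_S(x,y)$ is equivalent to bounds on $d(x,y)$ and on all $\angle_z(x,y)$.

**(K3)** (Local-to-global principle [CDP, Ch. 3].) From $\lambda,c$ one can compute $L,\lambda',c'$ with this property. If all subpaths of length at most $L$ of a path satisfy $\text{length}\le\lambda\cdot\text{distance}+c$, then the path satisfies $\text{length}\le\lambda'\cdot\text{distance}+c'$. If $c=0$, then after enlarging $L=L(\lambda)$ we may take $c'=0$.

**(K4)** If $\gamma$ is a geodesic of length $4\epsilon+6$, the number of $a\in A$ moving both its ends by at most $\epsilon$ is bounded in terms of $\epsilon$.

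For (K4), take a group vertex $u\in\gamma$ at distance at least $2\epsilon+2$ from both ends. Suppose $au\notin\gamma$. Follow $a\gamma$ from $au$ in each direction and then cross to the corresponding end of $\gamma$. These two paths meet only at $au$. So $au$ lies on an embedded circuit of bounded length containing an edge of $\gamma$. This leaves boundedly many choices for $au$, hence for $a$.

**Lemma 3.1.** *Let $A$ be a structured group.*

*(a) One can compute a finite set $\mathcal L(A)$ of finite subgroups such that every finite $C\le A$ has $h^{-1}Ch\in\mathcal L(A)$ for some $h$ with $|h|\le1+\max_{c\in C}|c|$.*

*(b) For homomorphisms $\alpha,\beta$ from a finite group to $A$, one can decide whether they are conjugate, and compute generators of the centraliser of the image of $\alpha$.*

*Proof.* (a) Choose a vertex $u$ minimising $\rho(u)=\max_{c\in C}d(u,c)$. Then $d(1,u)\le\max|c|$, and $Cu$ has bounded diameter [BH, III.Γ.3.3]. If $u$ is a cone vertex fixed by $C$, use the finite list of conjugacy classes of finite subgroups of the $P_i$.

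Otherwise, note that $\angle_z(a,b)\le2\kappa$ for $a,b\in Cu$ and every cone vertex $z\ne a,b$. If not, (K2) shows that for each $c\in C$ the vertex $z$ lies on $[c,a]$ or on $[c,b]$, so $\rho(z)<\rho(u)$.

Let $h=u$ if $u$ is a group vertex. Otherwise let $h$ be the second vertex of a geodesic from $u$ to another point of $Cu$. For each cone vertex $z$, every point of $Ch$ is joined to $Cu$ by a geodesic avoiding $z$. Thus $\angle_z(h,ch)\le4\kappa$, and $h^{-1}Ch$ lies in a bounded $d_S$-ball. Put all finite subgroups contained in that ball into $\mathcal L(A)$.

(b) Let $C$ be the image of $\alpha$ and suppose $\beta=\mathrm{ad}(g^{-1})\alpha$. Then $C$ moves $x=1$ and $y=g$ a bounded $d_S$-distance. So there is a bound $\theta$ for all $\angle_z(x,cx)$ and $\angle_z(y,cy)$. We claim that $d_S(u,cu)$ is bounded for each group vertex $u\in[x,y]$ and $c\in C$.

Hyperbolicity bounds $d(u,cu)$. Suppose that $\angle_z(u,cu)>3\theta+4\kappa$. By the triangle inequality, some $z_1\in\{z,c^{-1}z\}$ has $\angle_{z_1}(x,u)>\theta+2\kappa$, so $z_1\in[x,u]$. Likewise some $z_2\in\{z,c^{-1}z\}$ lies on $[u,y]$. Since $[u,z_2]$ avoids $z_1$, we get $\angle_{z_1}(c'x,z_2)>\kappa$ for all $c'\in C$. Hence $d(Cx,z_1)<d(Cx,z_2)$. This is impossible, as $z_1,z_2$ lie in one $C$-orbit. The claim follows.

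So the maps $\mathrm{ad}(u^{-1})\alpha$ lie in a computable finite set. Consecutive ones differ by conjugation by an element of $S$ or of some $P_i$. For $\alpha',\beta'$ in this set, the elements of $P_i$ conjugating one to the other form a computable coset, or there are none. If the image of $\alpha'$ lies in $P_i$, this is (V1). If $\alpha'(c)\notin P_i$, the equation $\alpha'(c)p=p\beta'(c)$ gives a path of bounded length from 1 to $p$ avoiding the cone vertex $P_i$, and (K1) applies.

We obtain a finite graph, labelled by conjugating elements, whose paths from $\alpha$ to $\beta$ spell exactly the possible $g$. This proves (b). ∎

From now on $G$ is as in Theorem B. Being virtually abelian is semidecidable from a presentation. So by running [DG] on all finite families of finite subsets, we make $G$ a structured group. Let $K$ be its graph.

**Lemma 3.2.** *There is a procedure whose input is a finitely generated $H\le G$ and finitely many vertices of $K$, and which halts if $H$ is undistorted. When it halts, it gives:*

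- *a connected $H$-invariant cocompact subgraph $Y\subset K$, containing 1 and the given vertices, and $\lambda$ with $d_Y\le\lambda d$;*
- *the $H$-orbits of vertices and edges of $Y$, and generators of the stabilisers;*
- *a finite presentation of $H$.*

*Proof.* Let $Y_\sigma$ be spanned by the group vertices within $d_S$-distance $\sigma$ of $H$, together with their adjacent cone vertices. Take $\sigma$ large enough that these group vertices are connected by $S$-edges and that $Y_\sigma$ contains the given vertices.

An undistorted subgroup is relatively quasiconvex [Hr, Theorem 1.5]. It therefore acts cocompactly on a connected quasi-isometrically embedded subgraph of $K$ [MW]. So $d_{Y_\sigma}\le\lambda_0d$ for some $\sigma,\lambda_0$.

For all pairs $(\sigma,\lambda_0)$ in parallel, put $L=L(\lambda_0)$. Consider the embedded paths in $Y_\sigma$ of length at most $L$ that cross cone vertices only by elements of the sets $\Pi_i(2L)$. Using the membership problem, we list finitely many such paths representing all $H$-orbits. By searching for paths in $Y_\sigma$, we try to verify $d_{Y_\sigma}\le\lambda_0d$ for their endpoints. If $H$ is undistorted, this succeeds for some pair.

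Suppose it succeeds, and put $Y=Y_\sigma$. If an embedded path of length at most $L$ crosses a cone vertex $z$ by an element outside $\Pi_i(2L)$, every geodesic between its ends passes through $z$. Cutting at such vertices proves the inequality for the ends of all embedded paths in $Y$ of length at most $L$. Now (K3) gives $\lambda$, and hence a hyperbolicity constant $\delta_Y$.

Join two neighbours in $Y$ of a cone vertex $z$ by an $S$-path in $Y$, and apply (K2) in $Y$ to each edge of the path. This joins them by a chain of neighbours of $z$ in $Y$, with steps in $\Pi_i(10\delta_Y)$. Form the finite graph whose vertices are the cosets $Hy$ of group vertices of $Y$, with edges $Hy\to Hyp$ for $p\in\Pi_i(10\delta_Y)$. Its components are the orbits of cone vertices of type $i$. Its loops at $Hy$ generate $y^{-1}Hy\cap P_i$. This gives the orbits and stabilisers.

Finally, filling the circuits of length at most $16\delta_Y$ makes $Y$ simply connected. They form finitely many orbits, which we can list. Killing them in the fundamental group of the quotient graph of groups, after subdividing inverted edges, presents $H$. ∎

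Being fibred is also semidecidable: enumerate $W$ and $t$, test normalisation by the membership problem, and run coset enumeration.

## 4. Blocks

A *marked group* has distinguished tuples $\mathbf b_j$, its *marks*, for some of the indices $j\le m$. A homomorphism *preserves marks* if it sends each mark to a conjugate of the corresponding mark.

A *block* $\mathbb B$ is a finite connected bipartite graph of groups of the following kind.

- A *rigid* vertex $v$ carries a finitely generated subgroup $H_v\le G$. The base vertex is rigid.
- A *flexible* vertex $w$ carries a finitely presented group $Q_w$, and is assigned one of the peripheral subgroups, written $P_w$.
- An edge $e$ from $v$ to $w$ carries $a_e\in G$, a subgroup $E_e\le P_w\cap a_e^{-1}H_va_e$, and a homomorphism $\varepsilon_e:E_e\to Q_w$. Its edge maps are $\mathrm{ad}(a_e)$ and $\varepsilon_e$.
- Each mark $\mathbf b_j$ is a tuple in a rigid group, given as a $G$-conjugate of $\mathbf l_j$.

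A *realisation* consists of homomorphisms $\psi_w:Q_w\to P_w$ and elements $p_e\in P_w$ with
$$\psi_w\varepsilon_e=\mathrm{ad}(p_e^{-1})|_{E_e}.$$
It defines a homomorphism $\varphi:\pi_1\mathbb B\to G$, using the inclusions of the $H_v$, the maps $\psi_w$, and the label $a_ep_e$ on $e$. Every realisation sends $\mathbf b_j$ to a conjugate of $\mathbf l_j$, by a conjugator $g$ with $|g|$ bounded in terms of $\mathbb B$.

By (V1) we can detect blocks with no realisation, and we always discard them. In the remaining blocks the $\varepsilon_e$ are injective.

Write $\pi\approx\pi_0$ if two homomorphisms agree up to conjugacy on every finite subgroup. Given an epimorphism $\pi:A\to A'$, say that $\varphi:A\to G$ *passes to* $\varphi':A'\to G$ if $\varphi$ is conjugate to $\varphi'\pi_0$ for some epimorphism $\pi_0\approx\pi$. This relation is preserved by composition.

**Remark 4.1.** Conjugating the edge maps of a graph of groups changes its fundamental group only by an isomorphism that is a conjugation on each vertex group. In a block, conjugating $\varepsilon_e$ is compensated by multiplying $p_e$ by an element of $\psi_w(Q_w)$.

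Suppose now that we replace a vertex group by a quotient, using either of two maps $\pi,\pi_0$ that agree up to conjugacy on each incident edge group. The two resulting fundamental groups are identified as above. If also $\pi\approx\pi_0$, the two induced epimorphisms are related by $\approx$, because finite subgroups are conjugate into vertex groups.

**Proposition 4.2.** *Let $B$ be a finitely presented marked group and let $R\ge0$. One can compute finitely many blocks $\mathbb B$ with virtually abelian flexible groups, and mark-preserving epimorphisms $B\to\pi_1\mathbb B$. Each block is declared to be one of:*

- ***fibred***: *one of its rigid groups is certified to be fibred;*
- ***regular***: *$\pi_1\mathbb B$ is given as a structured group, together with a constant $\lambda$.*

*Call a realisation $\varphi$ of a regular block **good** if it is injective, is not surjective, and satisfies $\lambda^{-1}|a|-\lambda\le|\varphi(a)|\le\lambda|a|$ for all $a$.*

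*Suppose $\psi:B\to G$ has $|\psi(s)|\le R$ for each generator $s$, and $\psi(\mathbf b_j)=g_j\mathbf l_jg_j^{-1}$ with $|g_j|\le R$ for each mark. Then $\psi$ passes to a realisation of a fibred block, or to a good realisation of a regular block, on the list.*

*Proof.* **Step 0: initial blocks.** Take a presentation complex $Z$ of $B$. For each mark attach an arc ending in a rose, with 2-cells identifying the resulting based loops with the entries of $\mathbf b_j$. This does not change the fundamental group.

Subdivide and label $Z$ so that the generators and arcs spell shortest $K$-paths for the $\psi(s)$ and $g_j$, and the roses spell $S$-words for the $\mathbf l_j$. A passage through a cone vertex is a single *peripheral* edge, labelled in some $P_i$. Insert nonperipheral edges labelled 1 on both sides of every peripheral edge.

The boundary of each 2-cell spells a loop in $K$. Suppose two of its peripheral sides cross the same cone vertex. Cut the cell along the two diagonals that form a quadrilateral with these sides. The diagonals have labels in the same $P_i$; declare them and the quadrilateral peripheral. Each of the two remaining cells has fewer peripheral sides.

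After boundedly many cuts, no nonperipheral cell visits a cone vertex twice. By (K1), the labels on all such cells lie in a computable finite set.

Let $Z'$ consist of all vertices, all nonperipheral edges and all closed nonperipheral cells. Let $Z''$ be the union of the closed peripheral edges and cells. There are finitely many possibilities for $Z$, for these subcomplexes, for the index $i$ of each component of $Z''$, and for the labels on $Z'$. We list those whose labels are consistent with the cells of $Z'$ and with the indices.

Van Kampen's theorem decomposes $B$ over the components of $Z'$, $Z''$ and $Z'\cap Z''$. Replace the groups of the components of $Z'$ and $Z'\cap Z''$ by their known images in $G$. Impose the resulting finitely many relations of the edge groups on the groups of the components of $Z''$. This gives a block $\mathbb B$ and a mark-preserving epimorphism $B\to\pi_1\mathbb B$. The map $\psi$ factors through a realisation, in which $a_e$ and $p_e$ are the labels of connecting paths in $Z'$ and $Z''$.

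We now process each block by Steps 1–4. Write $z_e$ for the cone vertex $a_eP_w$.

**Step 1: test the rigid groups.** If some $H_v=G$, the block is fibred. Otherwise run, for each $H_v$, the test for being fibred in parallel with Lemma 3.2. One of them halts, since $G\in\mathcal C$. If a fibred group is found, carry out Step 3, output the resulting blocks as fibred, and end this branch. Otherwise we have graphs $Y_v$ containing the incident $z_e$, with $d_{Y_v}\le\lambda_1d$ for a common $\lambda_1$.

**Step 2: fold at rigid vertices.** Enlarge each $E_e$ to $E'_e=P_w\cap a_e^{-1}H_va_e$, replacing $Q_w$ by $Q_w*_{E_e}E'_e$.

Suppose distinct edges $e,e'$ at $v$ have $z_e,z_{e'}$ in one $H_v$-orbit, say $a_{e'}=ha_ep$. Replace the data of $e'$ by $(a_e,E_e,\varepsilon_{e'}\mathrm{ad}(p^{-1}))$ and identify $e'$ with $e$. At the flexible end this produces an amalgam or an HNN extension over $E_e$. It still maps to $P_w$, since the path $\bar ee'$ now has its label in $P_w$.

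These operations preserve the fundamental group, and realisations carry over. Afterwards the $z_e$ at each $v$ lie in distinct $H_v$-orbits, and the edge groups are their full stabilisers.

**Step 3: make the flexible maps injective.** Apply Lemma 2.1 with $J=1$ at each flexible vertex. By Remark 4.1, every realisation passes to a realisation of one of finitely many blocks, with all $\psi_w$ injective.

**Step 4: output, and fold at flexible vertices.** Let $\mathbb B$ be one of these blocks, and put $A=\pi_1\mathbb B$. Glue copies of the $Y_v$ along the translates of the $z_e$, following the Bass–Serre tree. Call the resulting $A$-graph $\widetilde Y$, the copies its *pieces*, and the gluing points its *junctions*.

The graph $\widetilde Y$ is hyperbolic and cocompact. Every embedded circuit lies in a piece, so each edge lies on finitely many circuits of each length. By Bowditch's definition (see [MW]), $A$ is hyperbolic relative to the stabilisers of the cone vertices. Normal forms solve its word problem. So $A$ is a structured group. The Švarc–Milnor argument, applied to the known finite quotient, shows that the orbit map $(A,|\cdot|)\to\widetilde Y$ is a quasi-isometry with computable constants. We output $\mathbb B$ as regular, with $\lambda$ supplied by the claim below.

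Put $L=L(\lambda_1)$. The neighbours of $z_e$ in $Y_v$ form a set $a_eE_eF_e$, with $F_e\subset P_w$ finite and computable. Choose a finite $D_w\subset P_w$ containing 1, generators of $P_w$, and all sets $F_e\,\Pi_w(2L)\,F_{e'}^{-1}$ for edges $e,e'$ at $w$.

A *short turn* of a realisation consists of edges $e,e'$ at some $w$ and an element $q\in Q_w$ such that
$$\eta:=p_e\psi_w(q)p_{e'}^{-1}\in D_w,\qquad\text{with } q\notin\varepsilon_e(E_e)\text{ if }e=e'.$$

*Claim. A realisation with injective $\psi_w$ and no short turn is good, for a computable $\lambda$.*

The realisation gives an equivariant map $\widetilde Y\to K$ that embeds each piece. Consider two edges at a junction that lie in different pieces. Up to translation, their images end at $\psi_w(q_1)p_e^{-1}f$ and $\psi_w(q_2)p_{e'}^{-1}f'$, with $f\in F_e$ and $f'\in F_{e'}$. If $e=e'$, then $q_1^{-1}q_2\notin\varepsilon_e(E_e)$. Since there is no short turn, these endpoints cannot be joined in at most $2L$ steps while avoiding the image of the junction.

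Take a geodesic of $\widetilde Y$ of length at most $L$. Its image is embedded. Otherwise a shortest subpath with closed image would contain a junction in its interior, contradicting the previous paragraph. For the same reason, $K$-distance is additive at each of its junctions. So its length is at most $\lambda_1$ times the distance between the images of its ends. By (K3), the map $\widetilde Y\to K$ is a bi-Lipschitz embedding with a computable constant. This gives injectivity of $\varphi$ and the constant $\lambda$.

Suppose $\varphi$ were onto. Comparing stabilisers gives $\psi_w(Q_w)=P_w$ for each $w$. Since $1\in D_w$, there is only one edge $e$ at $w$. Since $D_w$ generates $P_w$, the map $\varepsilon_e$ is onto. So $A$ equals a single rigid group, and that group is $G$. This was excluded in Step 1, and the claim follows.

Now suppose there is a short turn. Branch over $w,e,e',\eta$. If $e=e'$, then $\eta\notin E_e$ because $\psi_w$ is injective, and we branch only over such $\eta$. Put
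$$J=\langle E_e,\eta\rangle\ \text{ if }e=e',\qquad J=\langle E_e,\eta E_{e'}\eta^{-1}\rangle\ \text{ if }e\ne e'.$$
Then $p_e^{-1}Jp_e\le\psi_w(Q_w)$. Apply Lemma 2.1 and Remark 4.1. After a finite branching we have a known map $\iota:J\to Q_w$ and may assume
$$\psi_w\iota=\mathrm{ad}(p_e^{-1})|_J,\qquad \varepsilon_e=\iota|_{E_e}.$$
If $e\ne e'$, we may also assume $\varepsilon_{e'}=\iota\,\mathrm{ad}(\eta)$ and $p_e=\eta p_{e'}$. We discard branches in which these new edge maps are not conjugate to the old ones; this is decidable by (V1).

Put $g=a_e\eta a_{e'}^{-1}$. It is the label of the path $e\,\iota(\eta)\,\bar e$ if $e=e'$, and of $e\bar e'$ otherwise. Let $v,v'$ be the rigid ends of $e,e'$. Replace $(E_e,\varepsilon_e)$ by $(J,\iota)$, delete $e'$ if $e'\ne e$, and proceed as follows.

- If $v=v'$, replace $H_v$ by $\langle H_v,g\rangle$.
- If $v\ne v'$, merge them into a vertex with group $\langle H_v,gH_{v'}g^{-1}\rangle$. Replace $a_{e''}$ by $ga_{e''}$ for the other edges $e''$ at $v'$, and conjugate the marks there by $g$.

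This is a fold, followed by replacing a rigid group by its image in $G$. It gives an explicit mark-preserving epimorphism, and the realisation factors through a realisation of the new block. Return the new block to Step 1.

**Termination.** The recursion is finitely branching, and the number of edges never increases. On an infinite branch this number would eventually be constant. From then on, every round would strictly enlarge some $E_e\le P_w$ and shrink none. This contradicts the ascending chain condition. By König's lemma the recursion is finite. ∎

## 5. Assemblies

Lemma 3.1(a) lets us recognise when $G$ is finite, and Theorem B is then trivial. So assume $G$ is infinite. Compute a bound $N$ for the orders of its finite subgroups.

An *assembly* $\mathbb A$ is a finite connected graph of groups with edge groups of order at most $N$. Each vertex is either *bare*, with a group of order at most $N$, or carries the fundamental group of a block produced by Proposition 4.2. Each of the $m$ marks belongs to exactly one block.

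A *realisation* of $\mathbb A$ is a homomorphism $\pi_1\mathbb A\to G$ whose restriction to each block group is conjugate to a realisation of that block. The assembly is *terminal* if it has a fibred block. A *solution* is a surjective realisation. If $\mathbb A$ is not terminal, we also require a solution to be injective on bare groups and good on blocks.

An edge is *inessential* if it is not a loop and its group maps onto the group of a bare endpoint. Absorbing that endpoint into the other one is a *collapse*, and the inverse is an *expansion*. All other edges are *essential*. Put
$$\chi(\mathbb A)=b_1+\sum_e|A_e|^{-2}-\sum_{v\text{ bare}}|A_v|^{-2},$$
where $b_1$ is the first Betti number of the graph.

Collapses preserve $\chi$. Contracting an essential edge to a non-bare vertex lowers $\chi$ by at least $1/(2N^2)$. Indeed, for a loop it drops by at least 1, and for a non-loop each bare endpoint has order at least $2|A_e|$. Contracting all edges in turn shows that $\chi\ge-1$. Set
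$$\chi_0=2k+m-1,\qquad n_0=2N^2(\chi_0+1),\qquad n=n_0(2N+5).$$

Call an assembly *trim* if it has no bare vertex of valence 1 or 2, not on a loop, at which all edge maps are onto.

**Lemma 5.1.** *A trim assembly with $\chi\le\chi_0$ has at most $n$ edges.*

*Proof.* Collapse until all edges are essential. At most $n_0$ edges remain, because contracting one of them to a non-bare vertex leaves the others essential.

The collapsed edges form a forest. Each component can be rooted so that every other vertex is bare and has the same group as its edge towards the root. This follows by induction on the collapses. When a component is absorbed through an edge, all groups on the path from its root to that edge are equal, so it can be rerooted there.

Count the non-root vertices. At most $2n_0$ are ends of edges outside the forest, and by trimness these include all leaves. Hence at most $2n_0$ have two or more children. Each remaining one has a single child, whose group is strictly smaller by trimness. There are at most $N$ of these on each path from a root to a leaf. So the forest has at most $2n_0(N+2)$ edges. ∎

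**Proposition 5.2.** *Let $\mathbb A$ be a non-terminal assembly with at most $n$ edges and $\chi(\mathbb A)\le\chi_0$. One can compute finitely many assemblies, its children, such that:*

1. *each child has at most $n$ edges, and $\chi\le\chi(\mathbb A)-1/(2N^2)$;*
2. *the group of each child is a mark-preserving quotient of $\pi_1\mathbb A$;*
3. *if $\mathbb A$ has a solution, so does some child.*

*Proof.* **Construction.** Consider assemblies with the same blocks as $\mathbb A$ and at most $n+1$ edges, in which every edge map into a block group has image in the list $\mathcal L$ of that group. There are finitely many.

Call two assemblies equivalent if they differ by isomorphisms of the graph and of the bare and edge groups, and by conjugation of edge maps. By Lemma 3.1 we can decide equivalence. We can likewise decide whether one assembly is equivalent to a collapse of another. So we can compute the set $\mathcal D$ of those connected to $\mathbb A$ by equivalences, collapses and expansions that never exceed $n+1$ edges.

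Take a member of $\mathcal D$ with at most $n$ edges and an essential edge $e$ of it. Let $B$ be the fundamental group of the subgraph consisting of $e$ and its ends. Apply Proposition 4.2 to $B$, with a constant $R$ specified below. For each output $\pi:B\to\pi_1\mathbb B$, replace the subgraph by one vertex carrying $\mathbb B$, and compose the incident edge maps with $\pi$. Keep the result if these edge maps are injective. These are the children, and (1) and (2) hold.

For (3), let $\varphi:A=\pi_1\mathbb A\to G$ be a solution. Let $A$ act on $K$ through $\varphi$.

**Carriers.** A *carrier* consists of an $A$-tree $\mathcal T$ and an equivariant family of sets $X_v\subset G$ indexed by its vertices. The tree has at most $n$ edge orbits, and is obtained from the Bass–Serre tree of $\mathbb A$ by collapses and expansions that never exceed $n+1$ edge orbits.

At block vertices the sets are fixed once and for all. If $\varphi|_{A_v}=\mathrm{ad}(g)\varphi_v$ with $\varphi_v$ good, then $X_v=g\,\varphi_v(A_v)$. At a bare vertex, $X_v$ may be any $A_v$-orbit of diameter at most $\mu$. Here $\mu\ge4\delta$ is a computable constant, large enough that such orbits exist and that all $X_v$ are $\mu$-quasiconvex in $K$.

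For an edge $e$ with ends $u,v$, put $\ell(e)=d(X_u,X_v)+\mu$. The *cost* of the carrier is
$$\sum_{e\in\mathcal T/A}(3N-|A_e|)\,\ell(e).$$

Removing a bare vertex that violates trimness does not increase the cost. For valence 2, the two edges have equal weights, and the new edge has $\ell\le\ell(e_1)+\ell(e_2)$. By Lemma 5.1, any single expansion of a carrier can therefore be turned back into a carrier at no extra cost.

**Claim.** *For each $s\ge0$ there is a computable $\rho(s)$ such that every carrier whose cost is within $s$ of the minimum has an edge with $\ell(e)\le\rho(s)$.*

The tree is not a point, because $G$ is infinite and good realisations are not surjective.

A *bridge* for an edge from $v$ to $u$ is a shortest geodesic $\gamma$ from $X_v$ to $X_u$. It satisfies $d(\gamma(j),X_v)=j$. Put $\nu=\mu+2\delta+1$. Since quadrilaterals are $2\delta$-slim, we have:

- **(B1)** If bridges $\gamma,\gamma'$ start in $X_v$ and $d(\gamma(t),\gamma'(t))\le r$, then $d(\gamma(j),\gamma'(j))\le4\delta$ for $\nu\le j<t-r-2\delta$.
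- **(B2)** Two bridges for the same oriented edge satisfy $d(\gamma(j),\gamma'(j))\le4\delta$ whenever $j$ is at least $\nu$ from both ends.

Fix a large $t$, chosen below, and suppose all bridges have length at least $2t+2\nu$. We first show that bridges $\gamma,\gamma'$ for distinct edges $e,e'$ leaving a vertex $v$ satisfy
$$d(\gamma(t),\gamma'(t))>4\delta.\tag{1}$$

Suppose not. For $i\le t$ let
$$D_i=\{h\in A_v: d(\gamma(j),h\gamma(j))\le4\delta\text{ for }\nu\le j\le i\}.$$
These sets are symmetric and decrease with $i$. By (B1), $D_iD_i\subset D_{i-15\delta}$. By (K4) and the injectivity of $\varphi$ on $A_v$, they have at most $N_1$ elements when $i\ge\nu+16\delta+6$, with $N_1$ computable. So for large $t$ there is $i$ with
$$t-15\delta N_1\le i\le t-15\delta\qquad\text{and}\qquad D_i=D_{i-15\delta}.$$
Then $D=D_i$ is a finite subgroup.

By (B2), the point $\gamma(t)$ is moved at most $12\delta$ by $A_e$, by $A_{e'}$, and by any $h\in A_v$ with $he=e'$. By (B1), all these elements lie in $D$.

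Expand at $v$, creating a bare vertex $x$ with group $D$ and moving the $D$-translates of $e$ and $e'$ to $x$. Put $X_x=Dy$, where $y$ is a group vertex among $\gamma(i-1),\gamma(i)$. This orbit has diameter at most $4\delta$.

The new edge has $\ell\le i+\mu$. Each edge end that moves in the quotient graph shortens its edge by at least $i-9\delta$, by (B1) and (B2). This includes the case where both ends of one loop move. There are two cases.

- If $e'\in A_ve$, one end moves. Since $D\supsetneq A_e$, the new edge has strictly smaller weight than $e$.
- Otherwise two ends move, each of weight at least $2N$, and the new edge has weight less than $3N$.

In both cases the cost drops by at least $i-4N(\mu+9\delta)$. Choose $t$ so that this exceeds $s$. After trimming we get a carrier of less than minimal cost, a contradiction. This proves (1).

Now consider the path $\bar\gamma\cdot[\gamma(0),\gamma'(0)]\cdot\gamma'$. The points $\gamma(0),\gamma'(0)$ are nearest-point projections to the quasiconvex set $X_v$. If they are farther apart than a constant depending on $\mu,\delta$, the length of this path exceeds the distance between its ends by a bounded amount. If they are close, the excess is, up to a bounded error, twice the length for which $\gamma,\gamma'$ fellow-travel. By (1) and (B1), that length is at most $t$ plus a bounded amount. So the excess is bounded in both cases.

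Let $u\ne v$ be vertices of $\mathcal T$. Join any point of $X_u$ to any point of $X_v$ by the bridges along the tree geodesic, connected by geodesics. If all bridges exceed a computable length, (K3) shows that the endpoints are more than 1 apart.

But $\varphi$ is onto, so the sets $X_v$ cover $G$. This contradicts the connectedness of the Cayley graph, and proves the claim.

**Finding a short essential edge.** Start with a carrier of minimal cost, and take the edge $e$ given by the claim. If it is inessential, collapse it. Every other edge lengthens by at most $2\ell(e)$, so the cost rises by at most $6nN\ell(e)$. Apply the claim again with the larger $s$. After at most $n$ repetitions we obtain a carrier with an essential edge $e$ of bounded length. Let $u,v$ be its ends, and put $C=A_e$.

**Normalising it.** Take closest points of $X_u$ and $X_v$. Let $y$ be the midpoint of a longest geodesic between points in the $C$-orbit of the first one. By hyperbolicity, $C$ moves $y$ a bounded distance. By quasiconvexity and slim quadrilaterals, $y$ lies within a bounded distance of both $X_u$ and $X_v$.

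Suppose $u$ is a block vertex. Each point $x_u\in X_u$ determines an identification of $A_u$ with its block group, under which $\mathrm{ad}(x_u^{-1})\varphi$ is the good realisation. Choose $x_u$ near $y$. The elements of $C$ then have bounded length $|\cdot|$ in the block group. By Lemma 3.1(a), moving $x_u$ a bounded distance puts $C$ in the list $\mathcal L$. If $u$ is bare, take any $x_u\in X_u$. Do the same at $v$.

With these choices for $e$, and any choices with images in the lists $\mathcal L$ for the other edges, the quotient graph of groups belongs to $\mathcal D$. The group $B$ of the edge $e$ is generated by the standard generators at its ends. For a loop we add the stable letter, which carries $(u,x_u)$ to $(v,x_v)$. Since $d(x_u,x_v)$ is bounded, $\mathrm{ad}(x_u^{-1})\varphi|_B$ satisfies the hypotheses of Proposition 4.2 for a constant $R$ computable from $\mathbb A$. This is the $R$ used in the construction.

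Hence $\varphi|_B$ is conjugate to $\varphi'\pi_0$, where $\pi_0\approx\pi$ for a listed $\pi$, and $\varphi'$ is a realisation that is good if the block is regular. The incident edge groups are finite and $\varphi$ is injective on them. So $\pi$ is injective on them and agrees there with $\pi_0$ up to conjugacy. By Remark 4.1, the corresponding child has a solution. ∎

## 6. Terminal assemblies

**Proposition 6.1.** *It is decidable whether a terminal assembly has a solution.*

*Proof.* **A virtually cyclic quotient detects surjectivity.** Let $H$ be a fibred rigid group, certified by $W$ and $t$. Let $G_0$ be the normal core of $\langle W,t\rangle$, and put $W_0=W\cap G_0$. Then $W_0$ has computable generators, is normal in $G_0$, and $G_0/W_0$ is cyclic. So $\bar G=G/\langle\!\langle W_0\rangle\!\rangle$ is virtually cyclic, possibly finite.

Suppose a subgroup $U$ contains $W_0$ and maps onto $\bar G$. Then $UG_0=G$, so $U$ contains every conjugate of $W_0$, and therefore $U=G$. The image of every realisation contains a conjugate of $W_0$. Thus a realisation is onto if and only if it maps onto $\bar G$.

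**Parametrising realisations.** A finite subgroup of a block group is conjugate into a vertex group of the block, and a conjugator can be found by search. So we can substitute the blocks into the assembly and obtain one graph of groups.

By Lemma 3.1(a) we may assume, after finite branching, that the homomorphism on each bare group is fixed. Suppose an edge $f$ of the assembly now ends at a flexible vertex $w$. By (V2), the restriction of $\psi_w$ to its group is $\mathrm{ad}(p^{-1})\beta$, with $\beta$ in a finite list. Branch over $\beta$, and treat $p\in P_w$ as a new unknown.

The unknowns at each flexible vertex are then constrained only by a system of equations in $P_w$, which (V1) solves. After factoring out the new unknowns, the label of each edge $f$ is constrained only to conjugate one fixed homomorphism of a finite group to another. By Lemma 3.1(b), such labels form a computable coset of a finitely generated subgroup, or there are none.

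So the images of realisations are, up to conjugacy, generated by explicit words in constants and parameters. The parameters range over a computable finite union of cosets of finitely generated subgroups of some $G^r$.

**The arithmetic test.** If $\bar G$ is finite, we check all cases. Otherwise let $\langle z\rangle\lhd\bar G$ be infinite cyclic of finite index. Split the image of the parameter set into finitely many cosets of subgroups of $\langle z\rangle^r$.

On each coset, the images of the generators in $\bar G/\langle z\rangle$ are constant, and we check whether they generate. If they do, the Schreier generators of the intersection with $\langle z\rangle$ are powers of $z$ whose exponents are affine functions of integer parameters. (A similar reduction appears in [FL].) It remains to decide whether a coset $\mathbf v+\Lambda$ of a subgroup $\Lambda\le\mathbb Z^q$ contains a vector whose entries have greatest common divisor 1.

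If $\mathbb Z\mathbf v+\Lambda$ has rank at most 1, there are at most two candidates. Otherwise such a vector exists exactly when no prime divides all entries of all vectors in $\mathbb Z\mathbf v+\Lambda$. Necessity is clear. For sufficiency, use Smith normal form to arrange $a\mathbf e_1\in\Lambda\subset a\mathbb Z^q$ with $a\ge1$. By the rank assumption we can choose $\mathbf v$ in its coset with $b=\gcd(v_2,\dots,v_q)\ne0$. Then $\gcd(v_1,a,b)=1$. By the Chinese remainder theorem, some $v_1+ja$ is prime to $b$. ∎

## 7. Proofs of the main results

*Proof of Theorem B.* For each $j$, apply Proposition 4.2 to the free group with basis $\mathbf b_j$, with $R$ bounding the lengths of the entries of $\mathbf l_j$. For each choice of one output block per $j$, form an *initial assembly*. It has a trivial bare vertex, $k$ loops at that vertex, and one edge to each block, and all its edge groups are trivial. It has $\chi=\chi_0$.

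Apply Proposition 5.2 repeatedly to the non-terminal assemblies. Since $\chi\ge-1$, the process has depth at most $n_0$ and produces finitely many assemblies. Answer yes exactly when one of the terminal ones has a solution. This is decidable by Proposition 6.1.

Suppose $(*)$ holds. Then some initial assembly has a solution. By Proposition 5.2(3), so does some terminal descendant.

Conversely, the group of each initial assembly is generated by $k$ elements and one conjugate of each mark. This property passes to mark-preserving quotients. Every realisation sends the $j$th mark to a conjugate of $\mathbf l_j$. So a solution of a terminal assembly gives $(*)$. ∎

*Proof of Theorem A.* By Selberg's lemma, $G$ has a torsion-free orientation-preserving subgroup $G_0$ of finite index. By Scott's core theorem and Thurston's hyperbolisation theorem (see [Ka]), $G_0$ is isomorphic to a geometrically finite Kleinian group $\Gamma$. This group is hyperbolic relative to free abelian groups of rank at most 2.

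By Druţu [Dr], a group quasi-isometric to a relatively hyperbolic group is hyperbolic relative to subgroups that embed quasi-isometrically in the original peripheral subgroups. So $G$ is hyperbolic relative to groups of at most quadratic growth. These are virtually abelian, by Gromov's theorem and the Bass–Guivarc'h formula.

By tameness [Ag1, CG] and the covering theorem of Thurston and Canary [Ca], a finitely generated subgroup of $\Gamma$ is of one of two kinds:

- It is geometrically finite. Then it is undistorted [Hr, Corollary 1.6].
- It contains the fibre group of a finite cover of $\mathbb H^3/\Gamma$ that fibres over the circle. Then it is fibred.

Both properties pass from $H\cap G_0\le G_0$ to $H\le G$. Thus $G\in\mathcal C$.

Finitely generated subgroups of $G_0$ are separable [Ag2, §9; Ws], and this property passes to finite extensions. Enumerating words and finite quotients therefore solves the membership problem uniformly from the presentation.

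Apply Theorem B with $m=0$ and $k=0,1,2,\dots$ to find the rank. A generating set of that size is then found by search. ∎

*Proof of Corollary C.* Locally quasiconvex hyperbolic groups lie in $\mathcal C$, and their membership problem is uniformly solvable [KW2, Proposition 2.1].

Limit groups are hyperbolic relative to finitely generated abelian groups [Da]. Their finitely generated subgroups are separable virtual retracts [Wi], hence undistorted. So Theorem B applies.

Virtually abelian groups lie in $\mathcal C$ and have uniformly solvable membership problem. If $G$ is virtually nilpotent, find by search a nilpotent normal subgroup $G_0$ of finite index. If a subgroup $U$ maps onto $G/[G_0,G_0]$, then $U\cap G_0$ maps onto the abelianisation of $G_0$. Nilpotence gives $U\supseteq G_0$, so $U=G$. Thus $G$ has the same rank as the virtually abelian group $G/[G_0,G_0]$.

For a hyperbolic link, apply Theorem B with $k=0$ and $m=1,2,\dots$, letting each $\mathbf l_j$ range over one chosen meridian per component. ∎
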